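\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{\mathsf{fib}}
\DeclareMathOperator{\cofib}{\mathsf{cofib}}
\DeclareMathOperator{\Map}{\mathsf{Map}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Emb}{\mathsf{Emb}}
\DeclareMathOperator{\Diff}{\mathsf{Diff}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Perf}{\mathsf{Perf}}
\def\TC{\mathsf{TC}}\def\THH{\mathsf{THH}}\def\Wh{\mathsf{Wh}}
\def\Sp{\mathsf{Sp}}\def\CE{\mathsf{CE}}\def\inv{\mathsf{inv}}
\def\cC{\mathcal C}\def\cCE{\mathcal{CE}}\def\cH{\mathcal H}\def\cM{\mathcal M}
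\def\cS{\mathcal S}\def\cW{\mathcal W}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\EE{\mathbb E}\def\QQ{\mathbb Q}\def\SS{\mathbb S}\def\TT{\mathbb T}\def\ZZ{\mathbb Z}
\def\sm{\smallsetminus}\def\ot{\otimes}

\begin{document}

\title{Factorization cohomology and the cyclotomic trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much of the stable concordance theory of a manifold is visible to invariants assembled from embedded disks. For a compact manifold $M$ of dimension at least three, the limit of the relative algebraic $K$-theory spectra $A(M,M\sm U)$, taken over the disjoint unions of disks $U\subset M$, is the integral topological cyclic homology of $M$. The map from $A(M)$ to this limit is the cyclotomic trace. We deduce that the embedding calculus tower of the stable concordance space converges to topological cyclic homology, so that its failure to converge to the concordance space is the fiber of the trace for $\ZZ[\pi_1M]$. We also identify each finite stage of the unstable tower in a range. As applications, the Farrell--Hsiang classes in the diffeomorphism groups of spheres act nontrivially on factorization homology, and the cyclotomic trace is the terminal map out of $K$-theory for which the Dundas--Goodwillie--McCarthy theorem holds.
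\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work concerns the strength of the locally determined invariants of manifolds. Ayala, Francis and Tanaka~\cite{AFT} prove that every homology theory for $d$-manifolds is factorization homology: its value on $M$ is a coend of a $d$-disk algebra against the presheaf $\EE_M=\Emb(-,M)$ on disjoint unions of Euclidean spaces. Thus $M\mapsto\EE_M$ is the universal such theory, and the spaces $\Map(\EE_M,\EE_N)$ form what they call a completion of the category of manifolds. We ask what is lost in this completion.

The space $\Map(\EE_M,\EE_N)$ is the limit of the Goodwillie--Weiss tower of $\Emb(M,N)$, see~\cite{BdBW}. In handle codimension at least three nothing is lost~\cite{GW,GK}. For diffeomorphisms something is. Krannich and Kupers~\cite{KK} prove that in high dimensions the discrepancy depends only on the tangential $2$-type, is an infinite loop space, and is nontrivial for spin manifolds. They do not identify it.

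Beyond surgery theory, the diffeomorphisms of a high-dimensional manifold are governed by its concordances, and stable concordances are governed by Waldhausen's $A$-theory. So the question has a precise form: what is the completion of $A$-theory? We prove that it is topological cyclic homology.

The result is best stated as a form of Poincar\'e duality. Let $M$ be a compact manifold, and let $U$ range over the open subsets consisting of a collar of $\partial M$ and finitely many disks, with disjoint smooth closures. For a functor $h$ from spaces to spectra, write $h(M,Z)$ for the cofiber of $h(Z)\to h(M)$. There is a \emph{scanning map}
\[
h(M)\longrightarrow\lim_U\,h(M,M\sm U)~.
\]
Its target is a \emph{factorization cohomology}, that is, a limit over the disks which index the colimit defining factorization homology. If $h$ is a generalized homology theory then scanning is an equivalence, and this is classical Poincar\'e duality.

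We study scanning for two nonlinear functors. For a connective ring spectrum $R$ and a connected space $X$, let $K_R(X)$ and $\TC_R(X)$ be the algebraic $K$-theory and the integral topological cyclic homology of $R[\Omega X]$. For the sphere spectrum we write $A(X)$ and $\TC(X)$. The fiber of the cyclotomic trace $K\to\TC$ is denoted $K^{\inv}$.

\begin{theorem}[Poincar\'e duality]\label{duality}
Let $M$ be a compact smooth manifold of dimension at least $3$, and let $R$ be a connective ring spectrum. In the square of scanning maps and cyclotomic traces
\[
\xymatrix{
K_R(M)\ar[r]\ar[d]&\lim_U K_R(M,M\sm U)\ar[d]^{\simeq}\\
\TC_R(M)\ar[r]^-{\simeq}&\lim_U\TC_R(M,M\sm U)
}
\]
the bottom and right maps are equivalences. So the scanning map for $K$-theory is the cyclotomic trace.
\end{theorem}

The upper right corner is defined with no reference to Hochschild homology, circle actions or primes. The equivalence is integral, and there is no hypothesis on the fundamental group.

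To state the geometric consequence, let $C(M)$ be the group of concordances of $M$, let $J=[-1,1]$, and let $\cC(M)=\colim_aC(M\times J^a)$ be the stable concordance space. Restricting a concordance to at most $n$ disks at a time gives the Goodwillie--Weiss approximations $C(M)\to T_nC(M)$ and $\cC(M)\to T_n\cC(M)$, for $n\leq\infty$; see Definition~\ref{towers}. Put
\[
\Wh(X)=\cofib\bigl(\Sigma^\infty_+X\to A(X)\bigr),\qquad
\Wh^{\TC}(X)=\cofib\bigl(\Sigma^\infty_+X\to\TC(X)\bigr)~.
\]
The stable parametrized $h$-cobordism theorem gives $\cC(M)\simeq\Omega^{\infty+2}\Wh(M)$. We prove the corresponding statement for the completion. The answer is the same whether one stabilizes the concordances or the finite stages of their tower.

\begin{theorem}\label{stable}
Let $M$ be a compact smooth manifold of dimension at least $3$. There are equivalences
\[
T_\infty\cC(M)~\simeq~\Omega^{\infty+2}\Wh^{\TC}(M)~\simeq~\lim_n\,\colim_a\,T_nC(M\times J^a)~,
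\]
under which the canonical maps from $\cC(M)$ to the outer terms are induced by the cyclotomic trace. If $M$ is connected, the fiber of these maps is
\[
\Omega^{\infty+2}K^{\inv}\bigl(\ZZ[\pi_1M]\bigr)~.
\]
\end{theorem}

The second equivalence comes from a statement about a single manifold. In Definition~\ref{Whn} we use Goodwillie's calculus of homotopy functors to define a tower of spectra $\Wh_n(M)$ under $\Wh(M)$. It depends only on the homotopy type of $M$, and its limit is $\Wh^{\TC}(M)$.

\begin{theorem}\label{finite}
Let $M$ be a compact smooth manifold of dimension $d\geq3$. There is a map of towers under $C(M)$
\[
\theta_n\colon T_nC(M)\longrightarrow\Omega^{\infty+2}\Wh_n(M),\qquad n\geq1,
\]
in which $\theta_n$ is $(d-3n-4)$-connected.
\end{theorem}

For a disk the completion is a familiar space.

\begin{cor}\label{disks}
For $d\geq3$ there is an equivalence $T_\infty\cC(D^d)\simeq\prod_p\Omega^{\infty+1}(\mathbb{CP}^\infty_{-1})^\wedge_p$.
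\end{cor}

There are also consequences for the completion of~\cite{AFT} itself, with no stabilization and no bound on the number of disks. For large odd $d$, Farrell and Hsiang~\cite{FH} found classes of infinite order in $\pi_{4j-1}\Diff(S^d)$ which come from $K_{4j+1}(\ZZ)$. The universal homology theory detects all of them.

\begin{cor}\label{spheres}
Let $i\geq1$. For all sufficiently large $d$, the map
\[
\pi_i\Diff(S^d)\ot\QQ\longrightarrow\pi_i\Aut(\EE_{S^d})\ot\QQ
\]
is injective.
\end{cor}

Finally, the case $M=S^3$ of Theorem~\ref{duality} has a consequence in which no manifold appears. Let $\cW$ be the full subcategory of small stable $\infty$-categories spanned by the categories $\Perf(R)$ with $R$ connective. Following~\cite{LT}, call a functor $E\colon\cW\to\Sp$ \emph{truncating} if it inverts $\Perf(R)\to\Perf(\pi_0R)$ for every connective $R$. The Dundas--Goodwillie--McCarthy theorem implies that $K^{\inv}$ is truncating. The trace is universal with this property.

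\begin{theorem}\label{universal}
If $E\colon\cW\to\Sp$ is truncating, then the space of natural transformations $E\to\TC$ is contractible. Consequently, if $K\to F$ is a natural transformation with truncating fiber, then the cyclotomic trace factors as $K\to F\to\TC$, uniquely up to contractible choice.
\end{theorem}

\begin{remark}
The range in Theorem~\ref{finite} shrinks as $n$ grows, and we do not prove that $T_\infty C(M)\to T_\infty\cC(M)$ is highly connected for a fixed $M$. So we identify the stable concordance analogue of the Disc-structure space of~\cite{KK}, but not that space itself.
\end{remark}

The proofs evaluate a Taylor tower outside its range of convergence. The maps $M\sm U\to M$ are $2$-connected, so the Taylor tower of $\TC_R$ on spaces over $M$ converges at each of them. For each stage of this tower, the limit of its values on the spaces $M\sm U$ is its value on the empty space. Theorem~\ref{duality} therefore amounts to showing that the tower of $\TC_R$ at $\emptyset\to M$ has limit zero. We show that the tower of the free loop space functor at $\emptyset\to M$ is pro-zero equivariantly for each cyclic group $C_p$. This is strong enough to survive the Tate constructions in the definition of $\TC$.

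Several earlier ideas enter. That $K^{\inv}$ should measure the failure of convergence is suggested by placing the $2$-type invariance of~\cite{KK} beside the theorem of~\cite{DGM}. We recall this analogy from the circle of work surveyed in~\cite{Ku}, and we claim the proof, not the expectation. Goodwillie's geometric map from concordances to the stable homotopy of the free loop space~\cite{Go1} is a precursor of the case $n=1$ of Theorem~\ref{finite}. Tillmann and Weiss~\cite{TW} recover the complement of a submanifold of codimension at least three from the complements of its finite subsets; we apply their construction when the submanifold is all of $M$. A comparison between Taylor towers and cardinality towers is central to the Poincar\'e/Koszul duality of Ayala and Francis~\cite{AF}.

On the algebraic side, the Taylor towers of stable mapping spaces and of relative $K$-theory were determined in pointed settings by Arone~\cite{Ar} and by Lindenstrauss and McCarthy~\cite{LM}. The closest forerunner of Theorem~\ref{universal} is the theorem of Corti\~nas~\cite{Co} which describes the fiber of the rational Chern character as infinitesimal cohomology of $K$-theory. The construction of the trace from factorization homology over $1$-manifolds in~\cite{AMR} is different from ours, and takes the circle as an input.

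The paper is organized as follows. Section 2 sets up limits over disks. Section 3 studies the Taylor tower of the free loop space at the empty space. Section 4 passes to topological cyclic homology and proves Theorems~\ref{duality} and~\ref{universal}. Section 5 treats concordances and proves Theorems~\ref{stable} and~\ref{finite}. Section 6 works out the examples of disks and spheres. Section 7 proves two lemmas of differential topology whose statements are used in Sections 2 and 5. A reader who cares only for $K$-theory can stop after Section 4.

\subsection{Conventions}

We write $\cS$ and $\Sp$ for the $\infty$-categories of spaces and spectra, and all limits, colimits and fibers are taken there. Ring spectra are associative. The circle group is $\TT$, and an action of a group $G$ is a functor out of $BG$. Manifolds are smooth and may have corners, which are rounded when necessary.

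A map is \emph{$c$-connected} if all its fibers are $(c-1)$-connected. For spectra this says that the fiber is $c$-connective. A cube is \emph{$c$-cartesian} if the map from its initial vertex to the limit of the others is $c$-connected. A map of $r$-cubes is regarded as an $(r+1)$-cube. We use the following facts from~\cite[\S1]{Go2} about maps of cubes $\cX\to\cY\to\cY'$.
\begin{itemize}
\item[(C1)] If $\cX\to\cY$ and $\cY$ are $c$-cartesian, so is $\cX$.
\item[(C2)] If $\cX\to\cY$ and $\cY\to\cY'$ are $c$-cartesian, so is $\cX\to\cY'$.
\item[(C3)] If $\cX\to\cY'$ is $c$-cartesian and $\cY\to\cY'$ is $(c+1)$-cartesian, then $\cX\to\cY$ is $c$-cartesian.
\end{itemize}

\section{Factorization cohomology}

In this section we recall the part of manifold calculus that we need. Our functors depend on an open set through its complement, so we index them by complements. Fix a compact $d$-manifold $M$.

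\subsection{Complements of disks}

\begin{definition}
Let $\cZ(M)$ be the poset of compact codimension zero submanifolds $Z$ of the interior of $M$, including $\emptyset$. Let $\cZ_n(M)$ consist of those $Z$ for which the closure of $M\sm Z$ is the disjoint union of a closed collar of $\partial M$ and at most $n$ closed disks. Put $\cZ_\infty(M)=\bigcup_n\cZ_n(M)$.

An inclusion $Z\subset Z'$ is an \emph{isotopy equivalence} if $Z$ and $Z'$ have a common closed collar neighborhood in the interior of $M$. An \emph{isotopy functor} is a functor from $\cZ(M)$ to $\cS$ or $\Sp$ which inverts isotopy equivalences.
\end{definition}

\begin{definition}
For an isotopy functor $F$ and $n\leq\infty$, let $T_nF$ be the right Kan extension of its restriction to $\cZ_n(M)$:
\[
T_nF(Z)=\lim_{Z\subset Z'\in\cZ_n(M)}F(Z')~.
\]
Thus $T_\infty F=\lim_nT_nF$. The \emph{factorization cohomology} of $M$ with coefficients in $F$ is $T_\infty F(\emptyset)=\lim_{\cZ_\infty(M)}F$.
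\end{definition}

The limits over $U$ in the introduction are the limits over $Z=M\sm U\in\cZ_\infty(M)$.

\subsection{Polynomial functors}

\begin{definition}
An isotopy functor $F$ is \emph{polynomial of degree $\leq n$} if the following holds. Let $Z\subset Z_0,\dots,Z_n$ satisfy $Z_i\cap Z_j=Z$ for $i\neq j$, and suppose that each $Z_S=Z\cup\bigcup_{i\in S}Z_i$ lies in $\cZ(M)$. Then the $(n+1)$-cube $S\mapsto F(Z_S)$ is cartesian.
\end{definition}

Such a functor is also polynomial of degree $\leq m$ for every $m\geq n$.

\begin{theorem}[{Weiss~\cite[\S\S3--6 and \S10]{We}}]\label{weiss}
For an isotopy functor $F$ and $n<\infty$, the functor $T_nF$ is an isotopy functor and is polynomial of degree $\leq n$. The map $F\to T_nF$ is an equivalence on $\cZ_n(M)$.
\end{theorem}

As usual, it makes no difference whether one uses all open disks or only those with disjoint smooth closures; compare~\cite{Pr}. Statements for spectra follow from those for spaces by applying $\Omega^\infty\Sigma^j$ for all $j$.

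If $Z\in\cZ_\infty(M)$ is the complement of a collar and of disks $D_1,\dots,D_k$, we call $S\mapsto Z\cup\bigcup_{i\in S}D_i$ a \emph{$k$-cube of disks}. The proof of the next lemma is deferred to \S\ref{handles}.

\begin{lemma}\label{estimate}
Let $F\to G$ be a map of polynomial functors of degree $\leq n$, and let $0\leq c\leq\infty$. Suppose that for $0\leq k\leq n$, evaluating $F\to G$ on any $k$-cube of disks gives a $(kd+c)$-cartesian $(k+1)$-cube. Then $F(Z)\to G(Z)$ is $c$-connected for all $Z\in\cZ(M)$.
\end{lemma}

\begin{cor}\label{extend}
Let $G$ be polynomial of degree $\leq n$. Then $G\simeq T_mG$ for $n\leq m\leq\infty$. Any map to $G$ from an isotopy functor $F$ extends over $T_nF$, uniquely up to contractible choice.
\end{cor}

\begin{proof}
For finite $m$, apply Lemma~\ref{estimate} with $c=\infty$ to $G\to T_mG$. The case $m=\infty$ follows by taking the limit. Since $G\simeq T_nG$ is a right Kan extension, maps into $G$ are the same as maps between the restrictions to $\cZ_n(M)$, where $F$ and $T_nF$ agree.
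\end{proof}

\begin{example}\label{excisive}
Let $h\colon\cS_{/M}\to\Sp$ be \emph{$n$-excisive}, that is, let it take strongly cocartesian $(n+1)$-cubes to cartesian cubes. The cubes $S\mapsto Z_S$ above are strongly cocartesian. So $h$ restricts to a polynomial functor of degree $\leq n$ on $\cZ(M)$, and
\[
h(\emptyset)~\simeq~\lim_{Z\in\cZ_\infty(M)}h(Z)~.
\]
In particular, the limit of a constant functor on $\cZ_\infty(M)$ is its value. Taking $h(Z)=\Sigma^\infty M/Z$ gives Poincar\'e duality for stable homotopy.
\end{example}

\section{Free loop spaces}

Fix a space $B$. In this section we study the functor
\[
\Lambda\colon\cS_{/B}\longrightarrow\Sp^{B\TT},\qquad\Lambda(X)=\Sigma^\infty_+LX,\qquad LX=\Map(\TT,X)~.
\]
We prove three facts about its Taylor tower: it converges at $2$-connected maps, its layers are induced from finite subgroups of $\TT$, and it is pro-zero at the empty space.

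\subsection{Taylor towers of unpointed spaces}

Let $F$ be a functor from $\cS_{/B}$ to a presentable stable $\infty$-category. Goodwillie~\cite[\S1]{Go3} constructs the universal $n$-excisive approximation $F\to P_nF$; see also~\cite[\S6.1.1]{Lu}. The value $P_nF(X)$ is a sequential colimit. Its $j$th term is a finite limit of values of $F$ on fiberwise joins of $X$ with $j$ nonempty finite sets. It follows that $P_nF(B)\simeq F(B)$, that $P_n$ is exact, and that $P_n$ commutes with colimit-preserving functors out of the target. We write $D_nF$ for the fiber of $P_nF\to P_{n-1}F$.

We use two estimates for spectrum-valued functors~\cite[Propositions 1.4--1.6]{Go3}. In both, $a$ is a constant.
\begin{itemize}
\item[(G1)] Suppose that $F$ takes each strongly cocartesian $(n+1)$-cube with $k_s$-connected initial edges, $k_s\geq2$, to a $(\sum k_s-a)$-cartesian cube. Then $F(X)\to P_nF(X)$ is $((n+1)c-a)$-connected whenever $X\to B$ is $c$-connected with $c\geq2$.
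\item[(G2)] Suppose that a natural map $F(X)\to G(X)$ is $((n+1)c-a)$-connected whenever $X\to B$ is $c$-connected with $c\geq2$. Then $P_nF\to P_nG$ is an equivalence.
\end{itemize}
The conclusion of (G2) holds at every object of $\cS_{/B}$, the empty space included. Indeed, every map to $B$ is $(-1)$-connected, and each fiberwise join raises connectivity by one.

\subsection{Convergence and layers}

The first lemma is due to Goodwillie. We repeat the argument in order to fix the constant.

\begin{lemma}\label{converge}
If $X\to B$ is $c$-connected with $c\geq2$, then $\Lambda(X)\to P_n\Lambda(X)$ is $(n+1)(c-1)$-connected. In particular, $D_k\Lambda(X)$ is $k(c-1)$-connective for $k\geq1$.
\end{lemma}

\begin{proof}
Let $\cX$ be a cube as in (G1). By the higher Blakers--Massey theorem~\cite[Theorem 2.3]{Go2}, a face of $\cX$ with set of directions $S$ is $(1+\sum_{s\in S}(k_s-1))$-cartesian. The functor $L$ preserves limits and lowers the connectivity of a map by at most one. So the corresponding face of $L\cX$ is $\sum_{s\in S}(k_s-1)$-cartesian. By the dual theorem~\cite[Theorem 2.6]{Go2}, the cube $L\cX$ is $(n+\sum(k_s-1))$-cocartesian. Hence the $(n+1)$-cube of spectra $\Lambda\cX$ is $\sum(k_s-1)$-cartesian. Apply (G1) with $a=n+1$.
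\end{proof}

\begin{lemma}\label{induced}
For $k\geq1$ and $X\in\cS_{/B}$, the spectrum with $\TT$-action $D_k\Lambda(X)$ is induced from the subgroup $C_k\subset\TT$.
\end{lemma}

\begin{proof}
Regard $B\TT$ as the space of $\TT$-torsors $O$. For a space $E$ over $O$, let $\Phi_O(E)$ be $\Sigma^\infty_+$ of its space of sections. Then $\Lambda(X)$ is the functor
\[
O~\longmapsto~\Sigma^\infty_+\Map(O,X)~\simeq~\colim_{\gamma\in\Map(O,B)}\Phi_O(\gamma^*X)~.
\]
Pullback along $\gamma$ preserves fiberwise joins, and colimits of spectra commute with finite limits. So $D_k\Lambda(X)$ is given by the same formula with $D_k\Phi_O$ in place of $\Phi_O$.

Since $O$ is a finite complex, $\Phi_O$ preserves filtered colimits, and therefore so does $D_k\Phi_O$. We now use Goodwillie's classification of homogeneous functors~\cite[\S\S2--5]{Go3}, \cite[\S6.1]{Lu}. Put $\widetilde E_t=\fib(\Sigma^\infty_+E_t\to\SS)$ for $t\in O$. The assignment
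\[
\partial~\longmapsto~\Bigl(E\mapsto\colim_{t\in(O^k)_{h\Sigma_k}}\partial_t\ot\widetilde E_{t_1}\ot\dots\ot\widetilde E_{t_k}\Bigr)
\]
is an equivalence from spectra parametrized by $(O^k)_{h\Sigma_k}$ to $k$-homogeneous functors $\cS_{/O}\to\Sp$ which preserve filtered colimits. It is natural in $O\in B\TT$, and hence so is its inverse.

It follows that the value of $D_k\Lambda(X)$ at $O$ is the colimit of a family of spectra over $\Map(O,B)\times(O^k)_{h\Sigma_k}$, naturally in $O$. That is, $D_k\Lambda(X)$ is a left Kan extension along
\[
\bigl(LB\times(\TT^k)_{h\Sigma_k}\bigr)_{h\TT}\longrightarrow B\TT~.
\]
The product of the coordinates is a $\Sigma_k$-invariant and $\TT$-equivariant map from $\TT^k$ to the circle with the action of weight $k$, which is $\TT/C_k$. So the displayed map factors through $(\TT/C_k)_{h\TT}=BC_k$. Left Kan extension along $BC_k\to B\TT$ is induction.
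\end{proof}

\subsection{The tower at the empty space}

\begin{prop}\label{prozero}
Let $p$ be a prime and $m\geq1$. The map
\[
P_{p(m+1)}\Lambda(\emptyset)\longrightarrow P_m\Lambda(\emptyset)
\]
is null as a map of spectra with $C_p$-action.
\end{prop}

\begin{proof}
Choose subsets $A_0,\dots,A_m\subset\TT$, each the union of a $C_p$-orbit of $p$ open arcs, so that all $p(m+1)$ arcs have disjoint closures. For $S\subset\{0,\dots,m\}$ put $A_S=\bigcup_{i\in S}A_i$ and
\[
L_S(X)=\Map(\TT\sm A_S,X)\underset{\Map(\TT\sm A_S,B)}{\times}LB~.
\]
A point of $L_S(X)$ is a loop in $B$ with a lift to $X$ away from $A_S$. These form an $(m+1)$-cube of spaces with $C_p$-action, with initial vertex $LX$. We obtain a $C_p$-equivariant natural map
\[
\Lambda(X)\longrightarrow H(X):=\lim_{S\neq\emptyset}\Sigma^\infty_+L_S(X)~.
\]
The functor $H$ has three properties.

First, $H(\emptyset)\simeq0$. Indeed, each $\TT\sm A_S$ is nonempty, so $L_S(\emptyset)=\emptyset$.

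Second, $H$ is $p(m+1)$-excisive. If $S\neq\emptyset$ then $\TT\sm A_S$ consists of $r=p|S|$ closed arcs, so $L_S(X)\simeq LB\times_{B^r}X^r$. The functor
\[
(X_1,\dots,X_r)\longmapsto\Sigma^\infty_+\bigl(LB\times_{B^r}(X_1\times\dots\times X_r)\bigr)
\]
preserves pushouts in each variable. Its restriction to the diagonal is therefore $r$-excisive~\cite[Proposition 3.4]{Go2}. Since $r\leq p(m+1)$, the limit $H$ is $p(m+1)$-excisive.

Third, $P_m\Lambda\to P_mH$ is an equivalence. The cube $S\mapsto L_S(X)$ is strongly cartesian because the $A_i$ are disjoint. If $X\to B$ is $c$-connected, then each edge of this cube is $(c-1)$-connected, since its fibers are spaces of extensions of a lift over finitely many $1$-cells. By~\cite[Theorem 2.4]{Go2} the cube is $(m+(m+1)(c-1))$-cocartesian. Hence $\Lambda(X)\to H(X)$ is $(m+1)(c-1)$-connected, and (G2) applies.

By the second and third properties, the map $P_{p(m+1)}\Lambda\to P_m\Lambda$ of functors to $\Sp^{BC_p}$ factors as
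\[
P_{p(m+1)}\Lambda\longrightarrow P_{p(m+1)}H\simeq H\longrightarrow P_mH\simeq P_m\Lambda~.
\]
Evaluate at $\emptyset$ and use the first property.
\end{proof}

\section{Poincar\'e duality for topological cyclic homology}

In this section we transfer the results of Section 3 to $\TC$, and combine them with Example~\ref{excisive}. Fix a connective ring spectrum $R$.

\subsection{Cyclotomic spectra}

We follow Nikolaus and Scholze~\cite[\S II.1]{NS}. A cyclotomic spectrum is a spectrum $Y$ with $\TT$-action, together with equivariant maps $\varphi_p\colon Y\to Y^{tC_p}$ for all primes $p$. These form a presentable stable $\infty$-category, and the forgetful functor to spectra is conservative and preserves colimits. Topological cyclic homology is the exact functor
\begin{equation}\label{formula}
\TC(Y)=\fib\Bigl(Y^{h\TT}\xrightarrow{~\varphi-\mathrm{can}~}\prod_p(Y^{tC_p})^{h\TT}\Bigr)~.
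\end{equation}

For a space $X$, let $\Perf(X;R)$ be the category of compact objects among functors from $X$ to $R$-modules. It is covariant in $X$, and for connected $X$ it is $\Perf(R[\Omega X])$. Applying $K$, $\THH$, $\TC$ and $K^{\inv}$ to it defines $K_R(X)$, $\THH_R(X)$, $\TC_R(X)$ and $K^{\inv}_R(X)$; see~\cite{BGT} for the trace as a natural map on stable $\infty$-categories. We use the following known results.
\begin{itemize}
\item[(T1)] As a spectrum with $\TT$-action, $\THH_R(X)$ is naturally $\THH(R)\ot\Lambda(X)$. This is Morita invariance together with the identification of the cyclic nerve of the $\infty$-groupoid $X$ with $LX$; see~\cite[\S IV.3]{NS}. The spectrum $\THH(R)$ is connective.
\item[(T2)] If $Y$ is an $m$-connective cyclotomic spectrum, then $Y^{tC_p}$ is $p$-complete \cite[Lemma I.2.9]{NS}, and $\TC(Y)^\wedge_p$ is $(m-1)$-connective~\cite[\S2]{CMM}.
\item[(T3)] The functor $K^{\inv}$ inverts every map of connective ring spectra which is an isomorphism on $\pi_0$. This is a case of the Dundas--Goodwillie--McCarthy theorem~\cite[Theorem 7.0.0.2]{DGM}; the integral $\TC$ used there agrees with~\eqref{formula} by~\cite[Chapter II]{NS}. In particular, $K^{\inv}_R$ inverts $2$-connected maps between spaces with finitely many components.
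\end{itemize}

\subsection{The Taylor tower of $\TC$}

Fix a space $B$. Regard $\THH_R$ as a functor from $\cS_{/B}$ to cyclotomic spectra, and form $P_n\THH_R$ in that category. By (T1), the underlying spectrum with $\TT$-action of $P_n\THH_R(X)$ is $\THH(R)\ot P_n\Lambda(X)$.

\begin{prop}\label{TCtower}
There is an equivalence of towers $P_n\TC_R\simeq\TC\circ P_n\THH_R$ under $\TC_R$. If $X\to B$ is $c$-connected with $c\geq2$, then $\TC_R(X)\to P_n\TC_R(X)$ is $((n+1)(c-1)-1)$-connected.
\end{prop}

\begin{proof}
Let $X\to B$ be $c$-connected with $c\geq2$. Put $m=(n+1)(c-1)$, and let $Y$ be the fiber of $\THH_R(X)\to P_n\THH_R(X)$. We show that $\TC(Y)$ is $(m-1)$-connective. Both assertions then follow from (G2), because $\TC\circ P_n\THH_R$ is $n$-excisive by exactness of $\TC$.

Write $\Hom(\QQ,-)$ for the mapping spectrum out of the rational sphere. There is a fiber sequence
\begin{equation}\label{fracture}
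\Hom(\QQ,\TC(Y))\longrightarrow\TC(Y)\longrightarrow\prod_p\TC(Y)^\wedge_p~.
\end{equation}
By Lemma~\ref{converge}, $Y$ is $m$-connective. So the third term is $(m-1)$-connective by (T2). The functor $\Hom(\QQ,-)$ preserves limits and annihilates $p$-complete spectra. By~\eqref{formula} and (T2), the first term is therefore $\Hom(\QQ,Y)^{h\TT}$.

By Lemma~\ref{converge} again, $Y$ is the limit of a tower of spectra with $\TT$-action whose layers are
\[
Y_k=\THH(R)\ot D_k\Lambda(X),\qquad k>n,
\]
and $Y_k$ is $k(c-1)$-connective. By Lemma~\ref{induced} and the projection formula, $Y_k$ is induced from $C_k$. Induction from $C_k$ is a colimit over the finite complex $\TT/C_k$, so it commutes with $\Hom(\QQ,-)$. Thus $\Hom(\QQ,Y_k)$ is induced from a rational spectrum with $C_k$-action.

A rational spectrum with an action of a finite group is a retract of one induced from the trivial group. So the same is true of $\Hom(\QQ,Y_k)$, and the norm map
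\[
\Sigma\Hom(\QQ,Y_k)_{h\TT}\longrightarrow\Hom(\QQ,Y_k)^{h\TT}
\]
is an equivalence~\cite[\S I.4]{NS}. The functor $\Hom(\QQ,-)$ lowers connectivity by at most one, so this spectrum is $k(c-1)$-connective.

We conclude that $\Hom(\QQ,Y)^{h\TT}$ is the limit of a tower whose layers are $m$-connective, with connectivities tending to infinity. It is therefore $m$-connective, and~\eqref{fracture} shows that $\TC(Y)$ is $(m-1)$-connective.
\end{proof}

\begin{theorem}\label{empty}
For every space $B$, the Taylor tower of $\TC_R$ on $\cS_{/B}$ satisfies
\[
\lim_nP_n\TC_R(\emptyset)\simeq0~.
\]
\end{theorem}

\begin{proof}
Put $E_n=P_n\THH_R(\emptyset)$. By Proposition~\ref{TCtower} and~\eqref{formula}, the limit in question is the fiber of a map
\[
\bigl(\lim_nE_n\bigr)^{h\TT}\longrightarrow\prod_p\bigl(\lim_nE_n^{tC_p}\bigr)^{h\TT}~.
\]
Fix a prime $p$. By Proposition~\ref{prozero}, each map $E_{p(m+1)}\to E_m$ is $C_p$-equivariantly null. So it is null both on underlying spectra and on $C_p$-Tate constructions. Hence the towers $E_n$ and $E_n^{tC_p}$ have pro-zero homotopy groups, and their limits vanish.
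\end{proof}

\subsection{Poincar\'e duality}

\begin{proof}[Proof of Theorem~\ref{duality}]
Let $d=\dim M$, and form Taylor towers over $B=M$. For $Z\in\cZ_\infty(M)$ the map $Z\to M$ is $(d-1)$-connected, and hence $2$-connected. By (T3), the trace $K_R(M,Z)\to\TC_R(M,Z)$ is an equivalence. So the right vertical map is an equivalence.

By Proposition~\ref{TCtower}, $\TC_R(Z)\simeq\lim_nP_n\TC_R(Z)$ for each such $Z$. Interchanging limits, and then applying Example~\ref{excisive} and Theorem~\ref{empty}, we obtain
\begin{equation}\label{vanish}
\lim_{Z\in\cZ_\infty(M)}\TC_R(Z)~\simeq~\lim_n\lim_{Z\in\cZ_\infty(M)}P_n\TC_R(Z)~\simeq~\lim_nP_n\TC_R(\emptyset)~\simeq~0~.
\end{equation}
The limit of the constant functor $\TC_R(M)$ is $\TC_R(M)$. So~\eqref{vanish} is the fiber of the bottom map, which is therefore an equivalence.
\end{proof}

\begin{example}
Take $M=D^3$. The complement of a collar and $k$ disks is a wedge of $k$ two-spheres, and $R[\Omega\bigvee_kS^2]$ is the free algebra over $R$ on $k$ generators of degree $1$. So $\TC(R)$ is a limit of the relative $K$-theory spectra of the augmentations of these free algebras.
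\end{example}

\subsection{A universal property of the trace}

\begin{proof}[Proof of Theorem~\ref{universal}]
Each $Z\in\cZ_\infty(S^3)$ is simply connected. So for connective $R$, the category
\[
\Perf(R)\ot\Perf(Z;\SS)\simeq\Perf(Z;R)\simeq\Perf(R[\Omega Z])
\]
lies in $\cW$. Its functor to $\Perf(R)$, induced by $Z\to\ast$, comes from a ring map which is an isomorphism on $\pi_0$. For $E\colon\cW\to\Sp$ define
\[
\Theta E=\lim_{Z\in\cZ_\infty(S^3)}E\bigl(-\ot\Perf(Z;\SS)\bigr)~.
\]
Since the limit of a constant diagram of this shape is its value, the maps $Z\to\ast$ give a map $\varepsilon_E\colon\Theta E\to E$, natural in $E$. It is an equivalence if $E$ is truncating. On the other hand, $\Theta\TC\simeq0$ by~\eqref{vanish}.

Let $E$ be truncating. By naturality of $\varepsilon$, the equivalence $\varepsilon_E^*$ factors as
\[
\Map(E,\TC)\longrightarrow\Map(\Theta E,\Theta\TC)\longrightarrow\Map(\Theta E,\TC)~.
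\]
The middle space is contractible, so the first is too. The same holds for every shift of $E$. Hence if $K\to F$ has fiber $E$, then $\Map(F,\TC)\to\Map(K,\TC)$ is an equivalence. Its fiber over the trace is the space of factorizations.
\end{proof}

\section{Concordances}

In this section we translate Theorem~\ref{duality} into geometry. Throughout, $R=\SS$, and $M$ is a compact manifold of dimension $d\geq3$.

\subsection{Concordance embeddings}

Let $I=[0,1]$. For a compact manifold $Z$, let $C(Z)$ be the group of diffeomorphisms of $Z\times I$ which are the identity near $Z\times0\cup\partial Z\times I$ and have the form $f\times\mathrm{id}$ near $Z\times1$. An embedding of codimension zero induces a homomorphism, by extending by the identity. Spinning a concordance around its free end gives the stabilization homomorphism $C(Z)\to C(Z\times J)$, which commutes with these extensions; see~\cite[\S2]{GKK}.

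Let $\cM$ be the category of compact manifolds in which a morphism $Z\to Z'$ is an embedding $Z\times J^a\to Z'$ of codimension zero, for some $a\geq0$. Then $C$ and $\cC$ are functors on $\cM$. So is the underlying space, by restriction to $Z\times0$.

\begin{theorem}[{Waldhausen, Jahren and Rognes~\cite[Theorems 0.1 and 0.3]{WJR}}]\label{wjr}
Let $\cH(Z)$ be the stable space of smooth $h$-cobordisms on $Z$, whose base point component is $B\cC(Z)$. There is an equivalence $\cH(Z)\simeq\Omega^{\infty+1}\Wh(Z)$, natural in $Z\in\cM$.
\end{theorem}

See also~\cite{GIMM} for the functoriality of $\cH$.

\begin{definition}\label{towers}
Define isotopy functors on $\cZ(M)$ by
\[
\CE_M(Z)=\fib\bigl(BC(Z)\to BC(M)\bigr),\qquad\cCE_M(Z)=\fib\bigl(B\cC(Z)\to B\cC(M)\bigr)~.
\]
Their values at $\emptyset$ are $C(M)$ and $\cC(M)$. For $n\leq\infty$ put
\[
T_nC(M)=T_n\CE_M(\emptyset),\qquad T_n\cC(M)=T_n\cCE_M(\emptyset)~.
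\]
\end{definition}

For $Z\in\cZ_\infty(M)$, the space $\CE_M(Z)$ is the usual space of concordance embeddings into $M$ of the disks complementary to $Z$; see~\eqref{CE} below. So $T_nC(M)$ is the Goodwillie--Weiss tower of concordance embeddings.

Put $G(Z)=\Omega^{\infty+2}\Wh(M,Z)$, the fiber of $\Omega^{\infty+1}\Wh(Z)\to\Omega^{\infty+1}\Wh(M)$. Theorem~\ref{wjr} gives natural maps
\begin{equation}\label{compare}
\CE_M\longrightarrow\cCE_M\longrightarrow G~.
\end{equation}
The second is an equivalence at $Z$ whenever the map of Whitehead groups $\pi_1\Wh(Z)\to\pi_1\Wh(M)$ is injective. This holds for $Z=\emptyset$, and for all $Z\in\cZ_\infty(M)$. The first map is controlled by the next lemma, proved in \S\ref{stability}.

\begin{lemma}\label{multi}
For $k\geq1$, evaluating $\CE_M\to\cCE_M$ on a $k$-cube of disks gives a $(kd+d-2k-3)$-cartesian $(k+1)$-cube.
\end{lemma}

\subsection{The finite stages}

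\begin{definition}\label{Whn}
Regard $\Wh$ as a functor on $\cS_{/M}$. For $n\geq1$ put
\[
\Wh_n(M)=\cofib\bigl(P_n\Wh(\emptyset)\to\Wh(M)\bigr)~.
\]
\end{definition}

\begin{lemma}\label{Whlimit}
\begin{enumerate}
\item There is an equivalence $\lim_n\Wh_n(M)\simeq\Wh^{\TC}(M)$ under $\Wh(M)$.
\item For $Z\in\cZ_\infty(M)$, the map $\Wh(Z)\to P_n\Wh(Z)$ is $((n+1)(d-2)-1)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The fiber of $\Wh\to\Wh^{\TC}$ is $K^{\inv}_{\SS}$. By (T3) and (G2), $P_nK^{\inv}_{\SS}$ is the constant functor at $K^{\inv}_{\SS}(M)$. So the trace gives an equivalence
\[
\Wh_n(M)\simeq\cofib\bigl(P_n\Wh^{\TC}(\emptyset)\to\Wh^{\TC}(M)\bigr)~.
\]
The functor $\Sigma^\infty_+$ is $1$-excisive and vanishes at $\emptyset$. Hence $P_n\Wh^{\TC}(\emptyset)\simeq P_n\TC(\emptyset)$, and (1) follows from Theorem~\ref{empty}.

At the $(d-1)$-connected map $Z\to M$, both $K^{\inv}_{\SS}$ and $\Sigma^\infty_+$ agree with their $n$-excisive approximations. So the map in (2) has the same fiber as $\TC(Z)\to P_n\TC(Z)$. Apply Proposition~\ref{TCtower}.
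\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
Put
\[
G_n(Z)=\Omega^{\infty+2}\cofib\bigl(P_n\Wh(Z)\to\Wh(M)\bigr)~.
\]
This is polynomial of degree $\leq n$ by Example~\ref{excisive}. By Corollary~\ref{extend}, the composite of~\eqref{compare} with $G\to G_n$ extends uniquely to $T_n\CE_M\to G_n$. These extensions form a map of towers, and $\theta_n$ is its value at $\emptyset$.

Let $c=d-3n-4$, which we may assume is nonnegative. We verify the hypothesis of Lemma~\ref{estimate}. On a $k$-cube of disks with $k\leq n$, the map $T_n\CE_M\to G_n$ is the composite
\[
\CE_M\longrightarrow\cCE_M\simeq G\longrightarrow G_n~.
\]
For $k=0$ all of these spaces are contractible. For $1\leq k\leq n$, the first map gives a $(kd+c)$-cartesian cube by Lemma~\ref{multi}.

The last map is $\Omega^\infty$ of a map of spectra with fiber $\Sigma^{-1}\fib(\Wh(Z)\to P_n\Wh(Z))$. By Lemma~\ref{Whlimit}, this fiber is $((n+1)(d-2)-2)$-connective at each vertex. Taking the total fiber of a $k$-cube lowers connectivity by at most $k$, and
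\[
(n+1)(d-2)-2-k~=~kd+c+(n-k)(d+1)~\geq~kd+c~.
\]
So the last map also gives a $(kd+c)$-cartesian cube. By (C2) so does the composite, and Lemma~\ref{estimate} shows that $\theta_n$ is $c$-connected.
\end{proof}

\subsection{The limit}

We first define the maps in the colimit of Theorem~\ref{stable}. Let $s\colon M\to M\times J$ be the morphism of $\cM$ given by $(x,t)\mapsto(x,t/2)$. Up to isotopy, it induces the stabilization map on $C$. It carries $Z\in\cZ(M)$ to $sZ=Z\times[-\frac12,\frac12]\in\cZ(M\times J)$, and so gives a map $\CE_M\to\CE_{M\times J}\circ s$.

The operation $s$ preserves unions, intersections and isotopy equivalences. So $(T_n\CE_{M\times J})\circ s$ is polynomial of degree $\leq n$, and Corollary~\ref{extend} gives a unique extension
\[
T_n\CE_M\longrightarrow(T_n\CE_{M\times J})\circ s~.
\]
Its value at $\emptyset$ is the stabilization map of towers $T_nC(M)\to T_nC(M\times J)$.

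\begin{proof}[Proof of Theorem~\ref{stable}]
By~\eqref{compare}, the map $\cC(M)\to T_\infty\cC(M)$ is $\Omega^{\infty+2}$ of the scanning map for $\Wh$. This is the cofiber of the map between the scanning maps for $\Sigma^\infty_+$ and for $A$. The former is an equivalence by Example~\ref{excisive}, and the latter is the cyclotomic trace by Theorem~\ref{duality}. This gives the first equivalence.

For the second, let $G'_n$ be the functor $G_n$ formed for $M\times J$. Naturality in Theorem~\ref{wjr} gives a commutative square of towers of functors on $\cZ(M)$
\[
\xymatrix{
\CE_M\ar[r]\ar[d]&G_n\ar[d]^{\simeq}\\
\CE_{M\times J}\circ s\ar[r]&G'_n\circ s~.
}
\]
The right map is an equivalence because $Z\to sZ$ and $M\to M\times J$ are homotopy equivalences. By the uniqueness in Corollary~\ref{extend}, the square still commutes when its left column is replaced by $T_n\CE_M\to(T_n\CE_{M\times J})\circ s$. So the maps $\theta_n$ commute with stabilization, and they define a map of towers under $\cC(M)$
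\[
\colim_aT_nC(M\times J^a)\longrightarrow\Omega^{\infty+2}\Wh_n(M)~.
\]
It is an equivalence for each $n$, by Theorem~\ref{finite}. Take the limit and apply Lemma~\ref{Whlimit}.

Finally, the fiber of $\Wh(M)\to\Wh^{\TC}(M)$ is $K^{\inv}(\SS[\Omega M])$ when $M$ is connected. This is $K^{\inv}(\ZZ[\pi_1M])$ by (T3).
\end{proof}

\begin{remark}
The same argument applies one delooping further. For connected $M$ we have shown that $\lim_Z\Wh(Z)\simeq K^{\inv}(\ZZ[\pi_1M])$, so Theorem~\ref{wjr} gives
\[
\lim_{Z\in\cZ_\infty(M)}\cH(Z)~\simeq~\Omega^{\infty+1}K^{\inv}\bigl(\ZZ[\pi_1M]\bigr)~.
\]
The left side is the space of stable $h$-cobordisms on $M$ which have been pushed off every finite union of disks, coherently in the disks. An $h$-cobordism admits such a structure if and only if its Whitehead torsion maps to zero in $\pi_1\Wh^{\TC}(M)$.
\end{remark}

\section{Examples}

In this section we insert known computations of the cyclotomic trace. They exhibit classes which the completion loses, classes which it adds, and classes which it retains.

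\subsection{Concordances of disks}

\begin{proof}[Proof of Corollary~\ref{disks}]
As in~\eqref{fracture}, the fiber of $\TC(\ast)\to\prod_p\TC(\ast)^\wedge_p$ is $\Hom(\QQ,\SS)^{h\TT}$. The spectrum $\Hom(\QQ,\SS)$ has homotopy only in degree $-1$, so both it and its homotopy fixed points lie in negative degrees. Hence $\Wh^{\TC}(\ast)\to\prod_p\Wh^{\TC}(\ast)^\wedge_p$ is an isomorphism on homotopy groups in degrees $\geq2$.

B\"okstedt, Hsiang and Madsen~\cite{BHM} show that $\TC(\ast)^\wedge_p\simeq(\SS\vee\Sigma\mathbb{CP}^\infty_{-1})^\wedge_p$, where the first summand is the unit. So $\Wh^{\TC}(\ast)^\wedge_p\simeq(\Sigma\mathbb{CP}^\infty_{-1})^\wedge_p$. Apply Theorem~\ref{stable}.
\end{proof}

\begin{example}
One has $\pi_3\Wh(\ast)\cong\ZZ/2$ and $\pi_2\mathbb{CP}^\infty_{-1}\cong\ZZ$; see~\cite{Ro1,Ro2}. So the map $\cC(D^d)\to T_\infty\cC(D^d)$ induces on fundamental groups the zero homomorphism
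\[
\ZZ/2\longrightarrow\widehat\ZZ~.
\]
By Theorem~\ref{finite}, it follows that $\pi_1C(D^d)\to\pi_1T_nC(D^d)$ is zero whenever $d\geq3n+6$.
\end{example}

\subsection{Diffeomorphisms}

For a compact manifold $N$ and an open subset $V\supset\partial N$, let $\Emb_\partial(V,N)$ be the space of embeddings which are the identity near $\partial N$. Let $T_\infty\Emb_\partial(V,N)$ be the limit of its Goodwillie--Weiss tower.

\begin{prop}\label{factor}
Let $M$ be a compact manifold of dimension at least $3$. The composite
\[
\Diff_\partial(M\times I)\longrightarrow C(M)\longrightarrow\Omega^{\infty+2}\Wh^{\TC}(M)
\]
factors through $T_\infty\Emb_\partial(M\times I,M\times I)$.
\end{prop}

\begin{proof}
Write $N=M\times I$. For $Z\in\cZ_\infty(M)$ put $V_Z=N\sm(Z\times[\frac13,\frac23])$. This is obtained from a collar of $\partial N$ by attaching $1$-handles, and $\dim N\geq4$. The tower converges in handle codimension at least three~\cite{GW,GK}, so $\Emb_\partial(V_Z,N)\simeq T_\infty\Emb_\partial(V_Z,N)$.

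An embedding of $V_Z$ restricts to a concordance embedding of $M\sm Z$. Using~\eqref{CE}, we obtain maps under $\Diff_\partial(N)$
\[
T_\infty\Emb_\partial(N,N)\to\lim_ZT_\infty\Emb_\partial(V_Z,N)\simeq\lim_Z\Emb_\partial(V_Z,N)\to T_\infty C(M)~.
\]
Compose with $T_\infty C(M)\to T_\infty\cC(M)$ and apply Theorem~\ref{stable}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{spheres}]
We first show that, for large $d$, each map in
\[
\pi_i\Diff_\partial(D^d)\to\pi_iC(D^{d-1})\to\pi_{i+2}\Wh(\ast)\to\pi_{i+2}\Wh^{\TC}(\ast)
\]
is rationally injective.

By~\cite{FH} and~\cite{Ig}, for fixed $j$ the group $\pi_j\Diff_\partial(D^e)$ is rationally trivial when $e$ is even and large. This handles the first map for even $d$. For odd $d$, its kernel is a quotient of $\pi_{i+1}\Diff_\partial(D^{d-1})$, and the same fact applies. The second map is an isomorphism by Igusa's stability theorem~\cite{Ig}.

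For the third map, the group $\pi_j\Wh(\ast)$ is finitely generated, and it is finite unless $j\equiv1\pmod4$. At an odd regular prime $p$, the $p$-completion of $K^{\inv}(\SS)$ has finite homotopy groups in positive degrees $j\equiv1\pmod4$. For both facts see~\cite{Ro2}, which builds on~\cite{BHM}. So an element of infinite order in $\pi_j\Wh(\ast)$ still has infinite order in $\pi_j\Wh^{\TC}(\ast)^\wedge_p$.

By Proposition~\ref{factor}, it follows that
\begin{equation}\label{discinj}
\pi_i\Diff_\partial(D^d)\longrightarrow\pi_iT_\infty\Emb_\partial(D^d,D^d)
\end{equation}
is rationally injective.

Now write $S^d=D_-\cup D_+$. By~\cite{BdBW}, $\Map(\EE_{S^d},\EE_{S^d})$ is the limit of $\Emb(U,S^d)$ over the disjoint unions of disks $U\subset S^d$. It maps to
\[
Y=\lim_{Z\in\cZ_\infty(D_+)}\Emb(S^d\sm Z,S^d)~.
\]
Both $\Diff(S^d)$ and $Y$ restrict to $\Emb(D_-,S^d)\simeq O(d+1)$, and the linear action gives compatible sections of these two maps. The induced map of fibers is $\Diff_\partial(D_+)\to T_\infty\Emb_\partial(D_+,D_+)$. Thus $\pi_i\Diff(S^d)\to\pi_iY$ is a map of split extensions of $\pi_iO(d+1)$, which is~\eqref{discinj} on the kernels. Its kernel is therefore torsion. Since it factors through $\pi_i\Aut(\EE_{S^d})$, the corollary follows.
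\end{proof}

\section{Differential topology of disks and handles}

This section contains the two deferred proofs. The first is a handle induction of the kind used in~\cite{GW}. The second is an application of the stability theorem for concordance embeddings.

\subsection{Proof of Lemma~\ref{estimate}}\label{handles}

For this proof we index functors by the closure $P$ of $M\sm Z$, so that they are contravariant in $P$. We prove the following statement for all $r\geq0$; the case $r=0$ is the lemma.
\begin{itemize}
\item[$(\ast_r)$] Let $h_1,\dots,h_r\subset M$ be disjoint handles of indices $q_1,\dots,q_r$ attached to $P$. Evaluating $F\to G$ on the manifolds $P\cup\bigcup_{i\in S}h_i$ gives an $e$-cartesian $(r+1)$-cube, where $e=c+\sum_i(d-q_i)$.
\end{itemize}
For $r>n$ the cubes for $F$ and for $G$ are both cartesian, so $(\ast_r)$ holds. We assume $(\ast_{r+1})$ with $r\leq n$, and prove $(\ast_r)$ by induction on $\sum q_i$.

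Suppose first that all $q_i$ are zero, so that $e=c+rd$. If $P$ is a collar of $\partial M$, the statement is the hypothesis of the lemma. A general $P$ is built from a collar by attaching handles one at a time. Each attachment gives a map from the new $(r+1)$-cube to the old one, and this map is $e$-cartesian by $(\ast_{r+1})$. By (C1), the new cube is $e$-cartesian if the old one is.

Now suppose that one of the handles, say $h=h_1$, has index $q>0$. For $P\subset Q\subset P\cup h$, let $\cX(Q)$ be the $r$-cube obtained from $F\to G$ using the handles $h_2,\dots,h_r$ attached to $Q$. Choose disjoint parallel thickened cocores $A,A'\subset h$. Let $Q_A$, $Q_{A'}$ and $Q_{AA'}$ be obtained from $P\cup h$ by cutting out the indicated cocores. Then:
\begin{itemize}
\item the inclusions of $P$ into $Q_A$ and $Q_{A'}$ are isotopy equivalences;
\item up to isotopy equivalence, $Q_{AA'}$ is $P$ with a handle of index $q-1$ attached;
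\item $A$ and $A'$ are disjoint handles of index $q$ attached to $Q_{AA'}$.
\end{itemize}
By induction, $\cX(Q_{AA'})\to\cX(P)$ is $(e+1)$-cartesian. The composite $\cX(Q_{A'})\to\cX(Q_{AA'})\to\cX(P)$ is an equivalence. So by (C3), the bottom row of
\[
\xymatrix{
\cX(P\cup h)\ar[r]\ar[d]&\cX(Q_A)\ar[d]\\
\cX(Q_{A'})\ar[r]&\cX(Q_{AA'})
}
\]
is $e$-cartesian. The whole $(r+2)$-cube is $(e+d-q)$-cartesian by $(\ast_{r+1})$. By (C1) the top row is $e$-cartesian. Since $\cX(Q_A)\simeq\cX(P)$, this is $(\ast_r)$.\qed

\subsection{Proof of Lemma~\ref{multi}}\label{stability}

Let $P$ be a compact submanifold of a manifold $N$, transverse to $\partial N$. A \emph{concordance embedding} is an embedding $P\times I\to N\times I$ for which the preimage of $N\times\{i\}$ is $P\times\{i\}$ for $i=0,1$, and which is the inclusion near $P\times0\cup(P\cap\partial N)\times I$. Write $\CE(P,N)$ for the space of these. The \emph{handle dimension} of $P$ is the least $p$ such that $P$ is built from a collar on $P\cap\partial N$ by attaching handles of index at most $p$.

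\begin{theorem}[{Goodwillie, Krannich and Kupers~\cite[\S2]{GKK}}]\label{gkk}
Let $N$ have dimension $m$. Let $P,Q_1,\dots,Q_r\subset N$ be disjoint compact submanifolds as above, whose handle dimensions $p,q_1,\dots,q_r$ are at most $m-3$. Put $N_S=N\sm\bigcup_{i\notin S}Q_i$. Then the $(r+1)$-cube of stabilization maps
\[
\CE(P,N_S)\longrightarrow\CE(P\times J,N_S\times J)
\]
is $\bigl(2m-p-5+\sum_i(m-q_i-2)\bigr)$-cartesian.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{multi}]
Let $Y$ be a compact $d$-manifold, let $D$ be a disjoint union of disks in its interior, and let $Y'$ be the closure of $Y\sm D$. By isotopy extension, restriction from $C(Y\times J^a)$ to $\CE(D\times J^a,Y\times J^a)$ has fiber $C(Y'\times J^a)$. The handle dimension of $D\times J^a$ is at most $a\leq(d+a)-3$, so the target is connected by Hudson's theorem~\cite{Hu}. Therefore
\begin{equation}\label{CE}
\fib\bigl(BC(Y'\times J^a)\to BC(Y\times J^a)\bigr)~\simeq~\CE(D\times J^a,Y\times J^a)~,
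\end{equation}
compatibly with stabilization, with inclusions in $Y$, and with restriction in $D$.

Put $F^a(Z)=\fib(BC(Z\times J^a)\to BC(M\times J^a))$, so that $F^0=\CE_M$ and $\colim_aF^a=\cCE_M$. By (C2), it suffices to prove the estimate for each map $F^a\to F^{a+1}$.

Consider the $k$-cube of disks given by $Z$ and $D_1,\dots,D_k$. By~\eqref{CE}, all vertices of the resulting $(k+1)$-cube are connected. So it suffices to prove the estimate for the $k$-cube of fibers over the base point in the direction of $D_1$; see~\cite[Proposition 1.18]{Go2}. For $S\subset\{2,\dots,k\}$ put $Y_S=Z\cup D_1\cup\bigcup_{i\in S}D_i$. By~\eqref{CE} again, this cube of fibers is
\[
\CE(D_1\times J^a,Y_S\times J^a)\longrightarrow\CE(D_1\times J^{a+1},Y_S\times J^{a+1})~.
\]
Apply Theorem~\ref{gkk} with $m=d+a$, $r=k-1$ and $p=q_i=a$. The cube is $e$-cartesian for
\[
e=2d+a-5+(k-1)(d-2)~\geq~kd+d-2k-3~.\qedhere
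\]
\end{proof}

\end{document}
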